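# ℓ-adic local systems and Higgs bundles: arbitrary ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective curve over $\mathbb F_q$ and $S$ a finite set of closed points. We count the Frobenius-fixed $\ell$-adic local systems of rank $n$ on $\overline X-\overline S$ whose local monodromies are prescribed and generic, but otherwise arbitrary. Wild ramification, multiplicities and Jordan blocks are allowed, in every characteristic. We prove that the count depends only on discrete invariants of the ramification. When $S$ is rational, it is given by a universal formula in $q$ and the Weil numbers of $X$. We express the count through meromorphic Higgs bundles, and deduce that it has the Lefschetz shape and the dominant term predicted by Deligne.

## 1. Introduction

On a compact Riemann surface, wild non-abelian Hodge theory [BB] matches irregular connections with meromorphic Higgs bundles. On both sides a singularity is described by Puiseux series. Over a finite field there is no such description: when the characteristic is small, an irreducible local Galois representation need not even be induced from a character. We show that the numerical consequences of a wild Hodge theory nevertheless hold for $\ell$-adic local systems.

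The counting problem goes back to Drinfeld [Dr]. Deligne [De, Conjecture 2.15] predicted that the number of irreducible local systems with given local monodromy, fixed by the $k$-th power of Frobenius, behaves like the number of points of a variety. The unramified case is due to Yu [Y1]. Tame cases were settled by Arinkin (see [De]), Deligne–Flicker [DF] and Yu [Y3]. Our starting point is [Y4], where the count for tame, regular semisimple and generic monodromy is identified with a count of logarithmic Higgs bundles. More recently, Abe and Yu [AY] proved a fixed-point formula on moduli spaces of tame isocrystals. None of these works treats wild ramification.

### 1.1. The counting problem

Let $X$ be smooth, projective and geometrically connected, of genus $g$, over a field $\mathbb F_q$ of characteristic $p\ne\ell$. For each $\bar v\in\overline S$, fix a rank $n$ local system $\mathfrak R_{\bar v}$ on the punctured henselian disc at $\bar v$, so that the family $\mathfrak R$ is fixed by Frobenius. Let $N_k(\mathfrak R)$ be the number of irreducible local systems on $\overline X-\overline S$ with these local monodromies that are fixed by $\mathrm{Frob}^k$.

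We always assume that the prime-to-$p$ parts of the $\det\mathfrak R_{\bar v}$, viewed as characters of $\widehat{\mathbb Z}^{p'}(1)$, have product $1$. Otherwise $N_k(\mathfrak R)=0$. Put
$$d=2+n^2(2g-2)+\sum_{\bar v\in\overline S}\big(n^2-\dim\operatorname{End}(\mathfrak R_{\bar v})+\operatorname{Sw}(\mathfrak R_{\bar v}\otimes\mathfrak R_{\bar v}^\vee)\big).$$

We call $\mathfrak R$ *generic* if every local system whose local monodromies have the same semisimplifications as the $\mathfrak R_{\bar v}$ is irreducible. This holds if one $\mathfrak R_{\bar v}$ is irreducible. It also holds if no choice of constituents, of the same total rank $0<n'<n$ at each point, satisfies the condition on determinants.

For irreducible representations $\sigma,\sigma'$ of an inertia group, put
$$\operatorname{sw}(\sigma,\sigma')=\frac{\operatorname{Sw}(\sigma\otimes\sigma'^\vee)}{\dim\sigma\,\dim\sigma'},\qquad D_\sigma(y)=\min\{\dim\sigma'':\operatorname{sw}(\sigma,\sigma'')\le y\},$$
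where $\sigma''$ runs over all irreducible representations with finite image. The step function $D_\sigma$ plays the role of the Puiseux characteristic of a plane branch.

**Definition 1.1.** Let $\Sigma$ be the set of pairs $(\bar v,\sigma)$ with $\sigma$ an irreducible constituent of $\mathfrak R_{\bar v}$. The *numerical type* of $\mathfrak R$ consists of:

- the map $\Sigma\to\overline S$ with its Frobenius action;
- for each $\sigma$, its dimension, the function $D_\sigma$, and the partition $\nu_\sigma$ giving its Jordan blocks in $\mathfrak R_{\bar v}$;
- the numbers $\operatorname{sw}(\sigma,\sigma')$ for constituents at the same point.

Let $\mathbb K$ be the ring of rational functions over $\mathbb Q$ in one variable with no pole at a prime power.

**Theorem 1.2.** *Let $\mathfrak R$ be generic.*

1. *For given $X$ and $S$, the numbers $N_k(\mathfrak R)$ depend only on the numerical type of $\mathfrak R$.*
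2. *Suppose $S\subseteq X(\mathbb F_q)$. There is $P\in\mathbb K[z_1,\dots,z_{2g}]$, depending only on $g$ and the numerical type, such that*
$$N_1(\mathfrak R)=P(q;\alpha_1,\dots,\alpha_{2g}).$$
*Here the $\alpha_i$ are the Frobenius eigenvalues on $H^1(\overline X)$, with $\alpha_i\alpha_{i+g}=q$.*

The proof computes $P$ by a finite recursion from Mellit's formula for parabolic bundles [Me]. In particular, the same $P$ serves in all characteristics, including those dividing $n$.

### 1.2. Higgs bundles and Deligne's conjecture

In §4 we attach to suitable polar parts $o$ along $S$ a quasi-projective variety $\mathfrak M^e(o)$ of stable meromorphic Higgs bundles of rank $n$ and degree $e$ coprime to $n$. When the $\mathfrak R_{\bar v}$ are semisimple, we call $o$ *similar* to $\mathfrak R$ if it has the same discrete invariants (Definition 4.1.1). Such an $o$ exists whenever Frobenius acts trivially on $\Sigma$, hence always after a finite extension of $\mathbb F_q$.

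**Theorem 1.3.** *Let $\mathfrak R$ be generic and semisimple, and let $o$ be similar to $\mathfrak R$. Then*
$$N_k(\mathfrak R)=q^{-kd/2}\,|\mathfrak M^e(o)(\mathbb F_{q^k})|\qquad\text{for all }k\ge1.$$
*If it is not empty, $\mathfrak M^e(o)$ is smooth and geometrically irreducible of dimension $d$.*

For tame regular $\mathfrak R$, this equality is the main theorem of [Y4]. Formula (5.2.1) extends it to all generic $\mathfrak R$.

**Theorem 1.4.** *Let $\mathfrak R$ be generic.*

1. *There are $q$-Weil integers $a$ and integers $m_a$ such that $N_k(\mathfrak R)=\sum_a m_aa^k$ for all $k\geq1$. If Frobenius acts trivially on $\Sigma$, the $a$ are Laurent monomials in $q$ and the $\alpha_i$.*
2. *Either $N_k(\mathfrak R)=0$ for all $k$, or $N_k(\mathfrak R)=q^{kd/2}(1+O(q^{-k/2}))$.*

Genericity is used only to exclude Eisenstein series and self-twists in §3.3. We do not settle the non-generic case. For it we prove only the sharp upper bound $N_k(\mathfrak R)\le q^{kd/2}(1+O(q^{-k/2}))$, in Appendix A.

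### 1.3. Main ingredients of the proof

As in [Y4], the Langlands correspondence and a vanishing argument of Chaudouard [Ch] reduce the count to the unipotent term of a trace formula. Our test function is the character of a Bushnell–Kutzko type. For large $p$ one can compare it with the Fourier transform of an orbit, as in Murnaghan's work [Mu]. For small $p$ there is no exponential map with which to do this.

We therefore compare the integrals of the two functions, by showing that they obey the same recursion. On nilpotent elements, either function can be rewritten in terms of functions of the same kind attached to nearby points of the building and to a deeper level. This step is modelled on the descent arguments of Waldspurger [Wa] and DeBacker [DB] for invariant distributions. The unipotent term is not invariant, so moving in the building produces terms from Levi subgroups. An exact formula for constant terms (Proposition 2.4.2) controls them.

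The upper bound of Appendix A comes from the functional equation of Rankin–Selberg $L$-functions. It forces the moduli spaces to be irreducible.

## 2. Semisimple characters and the local Langlands correspondence

### 2.1. General notation

We fix $\overline{\mathbb Q}_\ell\cong\mathbb C$ and a non-trivial character $\psi_0$ of $\mathbb F_q$. In this section $F$ is the local field at some $v\in S$. It has residue field $\Bbbk$ of cardinality $q_v$ and a uniformizer $\varpi$ of valuation $1$. Put $\psi(a)=\psi_0(\operatorname{Tr}_{\Bbbk/\mathbb F_q}\operatorname{res}(a\,d\varpi/\varpi))$. We write $\operatorname{av}$ for an average.

Let $V=F^n$ and $A=\operatorname{End}V$. A *norm* is an additive norm $x:V\to\mathbb Q\cup\{\infty\}$, that is, a rescaled lattice sequence. It gives a valuation $\operatorname{val}$ on $A$ and lattices
$$\mathfrak a_r(x)=\{\operatorname{val}\ge r\},\qquad \mathfrak a_{r+}(x)=\{\operatorname{val}>r\}.$$
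Put $G_x=\mathfrak a_0^\times$ and $G_x^+=1+\mathfrak a_{0+}$.

Bold letters denote associated graded objects, so $\mathbf A=\operatorname{End}_{\mathbf F}\mathbf V$. Dimensions of homogeneous pieces are taken over $\Bbbk$. The pairing $\psi_b(Y)=\psi(\operatorname{tr}bY)$ makes $\mathbf A_r$ dual to $\mathbf A_{-r}$. Two flags in $V$ with the same graded flag are conjugate under $G_x^+$.

Let $E=\prod E_i\subseteq A$ be a product of fields. An *$E$-norm* is a norm split by a decomposition of $V$ into lines $V_j$ over the $E_i$, and equal on each $V_j\cong E_i$ to the valuation plus a constant $x_j$. We call the $x_j$ its *positions*. Every $\mathbf E$-stable graded flag lifts to an $E$-stable flag. Its *type* is the list of graded dimensions of its pieces over the $\mathbf E_i$.

### 2.2. Facts on semisimple characters

We call $(\beta,x)$ a *semisimple pair* if the stratum $[x,\cdot,0,\beta]$ is semisimple in the sense of Stevens. Then $E=F[\beta]$ is a product of fields $E_i$, and $x$ is an $E$-norm. It may be replaced by any other $E$-norm. Let $B$ be the centralizer of $\beta$.

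We quote the following facts. They are due to Bushnell–Kutzko [BK, Chapters 1–3 and §5.1] when $E$ is a field, and to Stevens [St, §3] in general. See [Da, §7] and [Sk] for accounts with no restriction on $p$, and [Sk] for (S6).

**(S1)** If $\beta\ne0$, there is $r(\beta)\in\frac1{n!}\mathbb Z_{>0}$, minus the critical exponent, independent of $x$ and with two properties. For every $Y\in A$ there is $b\in B$ with $\operatorname{val}(Y-b)\ge\operatorname{val}[\beta,Y]+r(\beta)$. There is a semisimple pair $(\gamma,x)$ with $c=\beta-\gamma\in\mathfrak a_{-r(\beta)}$ and $r(\gamma)>r(\beta)$. Here $r(0)=\infty$, and the passage from $\beta$ to $\gamma$ reaches $0$ in finitely many steps.

**(S2)** There are rings $\mathfrak h\subseteq\mathfrak j\subseteq\mathfrak a_{0+}$, both equal to $\mathfrak a_{0+}$ if $\beta=0$. In general
$$\mathfrak h=B\cap\mathfrak a_{0+}+\mathfrak h_\gamma\cap\mathfrak a_{r(\beta)/2+},\qquad \mathfrak j=B\cap\mathfrak a_{0+}+\mathfrak j_\gamma\cap\mathfrak a_{r(\beta)/2},$$
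and the second summands equal $\mathfrak h\cap\mathfrak a_{r(\beta)/2+}$ and $\mathfrak j\cap\mathfrak a_{r(\beta)/2}$. A *semisimple character* $\theta$ of $1+\mathfrak h$ has these properties.

- It is normalized by $1+\mathfrak j$ and by $B\cap G_x$. Its intertwining set is $(1+\mathfrak j)B^\times(1+\mathfrak j)$.
- A unique irreducible representation of $1+\mathfrak j$ contains it. That representation has dimension $[\mathfrak j:\mathfrak h]^{1/2}$.
- On $\mathfrak h\cap\mathfrak a_{r(\beta)/2+}$ we have $\theta(1+Y)=\theta_\gamma(1+Y)\psi_c(Y)$, for a semisimple character $\theta_\gamma$ attached to $\gamma$.
- It factors through the determinant if $\beta\in F$, and is trivial if $\beta=0$.

**(S3)** For $s\geq0$ let $\mathcal Z_s=1+\{Y\in\mathfrak a_{0+}:[\beta,Y]\in\mathfrak a_{-s}\}$, and put $\partial g=g\beta g^{-1}-\beta$. Let $0<s<r(\beta)$. Each $g\in\mathcal Z_s$ normalizes $\mathfrak h\cap\mathfrak a_s$, and on this lattice
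$$\theta(1+g^{-1}Yg)=\theta(1+Y)\psi_{\partial g}(Y).$$
The normalizer in $G_x^+$ of the restriction of $\theta$ to $1+\mathfrak h\cap\mathfrak a_{s+}$ is generated by $\mathcal Z_s$ and $1+\mathfrak j$.

**(S4)** Take an $E$-stable decomposition of $V$ that splits $x$. The restrictions of $(\beta,x)$ to the summands are semisimple pairs. The rings $\mathfrak h,\mathfrak j$ are the sums of their blocks, and the diagonal blocks are the rings of these pairs. The character $\theta$ restricts to semisimple characters on the diagonal blocks, and is trivial on block unipotent elements.

**(S5)** For another $E$-norm $x'$ there is a semisimple character attached to $(\beta,x')$, the *transfer* of $\theta$, which agrees with $\theta$ wherever both are defined.

**(S6)** On the summand $V^i$ belonging to $E_i$, the character $\theta$ is simple, with an endo-class $\Theta_i$. For $0\le s<r(\beta)$, the truncations of the $\Theta_i$ to levels $>s$ are pairwise distinct. Every family of distinct endo-classes, with any multiplicities $m_i=\dim_{E_i}V^i$, arises in this way. This family is the *endo-parameter* of $\theta$.

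### 2.3. Graded centralizers

For $r>0$, let $\mathbf C^r\subseteq\mathbf A$ be spanned by the leading terms of the $Y$ with
$$\operatorname{val}[\beta,Y]>\operatorname{val}Y-r.$$
It increases with $r$, and $\mathbf C^{r+}$ denotes its value just after $r$. Let $\bar c\in(\mathbf B_\gamma)_{-r(\beta)}$ represent the character $\psi_c$ of $(\mathbf B_\gamma)_{r(\beta)}$, for the duality given by the reduced trace of $\mathbf B_\gamma$. Put
$$w=\int_0^\infty(n^2-\operatorname{rank}_{\mathbf F}\mathbf C^s)\,ds.$$

**Lemma 2.3.1.**

1. *We have $\mathbf C^r=\mathbf B$ for $r\le r(\beta)$, $\mathbf C^r=\mathbf C^r_\gamma$ for $r>r(\beta)$, and $\mathbf E=\mathbf E_\gamma[\bar c]$. Hence $\mathbf C^r=\operatorname{End}_{\mathbf E^r}\mathbf V$ for a decreasing family of products of graded fields $\mathbf E^r\subseteq\mathbf E$, equal to $\mathbf F$ for large $r$.*
2. *For $s\ge0$, $\partial$ induces a homomorphism from $\mathcal Z_s$ onto the annihilator of $\mathbf C_s^{s+}$ in $\mathbf A_{-s}$.*
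3. *We have $\sum_{s\ge0}\operatorname{codim}\mathbf C_s^{s+}=w$ and $[\mathfrak a_{0+}:\mathfrak h][\mathfrak a_{0+}:\mathfrak j]=\prod_{s>0}[\mathbf A_s:\mathbf C_s^{s+}]$.*

*Proof.* (1) The first two claims follow from (S1). Suppose $\operatorname{val}[\beta,Y]>\operatorname{val}Y-r(\beta)$. By (S1) for $\gamma$, we can write $Y=b+Y'$ with $b\in B_\gamma$ and $\operatorname{val}Y'>\operatorname{val}b$. The condition then says that $[c,b]+[\gamma,Y']$ vanishes in degree $\operatorname{val}b-r(\beta)$.

Now $[\gamma,A]$ is the annihilator of $B_\gamma$, and passing to graded objects commutes with taking annihilators. By (S1), a suitable $Y'$ exists for a given $b$ exactly when the class of $[c,b]$ annihilates $\mathbf B_\gamma$. This means that the leading term of $b$ commutes with $\bar c$. So $\mathbf B$ is the centralizer of $\mathbf E_\gamma[\bar c]$, and the double centralizer theorem for one endomorphism gives $\mathbf E=\mathbf E_\gamma[\bar c]$.

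(2) If $s\ge r(\beta)$, replacing $\beta$ by $\gamma$ changes nothing. If $s<r(\beta)$, then (S1) writes each element of $\mathfrak a_{-s}$ annihilating $B$ as $[Y,\beta]$ with $\operatorname{val}Y>0$. Moreover $\partial(1+Y)\equiv[Y,\beta]$.

(3) For each jump $r$, put $\Delta_r(s)=\dim(\mathbf C^{r+}/\mathbf C^r)_s$. This function is even and has period $1$. The form $\psi_c([\cdot,\cdot])$ on $\mathbf B_\gamma$ has radical $\mathbf B$. Hence $\Delta_r(s)=\Delta_r(r-s)$ for $r=r(\beta)$, and likewise for every jump. So $\Delta_r$ also has period $r$, and
$$\sum_{0\le s<r}\Delta_r(s)=r\sum_{0\le s<1}\Delta_r(s).$$
Summing over $r$ gives the first formula. By (S2), $\mathbf h_s=\mathbf C_s^{2s}$ and $\mathbf j_s=\mathbf C_s^{2s+}$ for $s>0$. The second formula follows from
$$\sum_{0<s\le r/2}\Delta_r(s)+\sum_{0<s<r/2}\Delta_r(s)=\sum_{0<s<r}\Delta_r(s).\qquad\square$$

The algebras $\mathbf C^r$ decompose along the blocks $\operatorname{Hom}(V_j,V_{j'})$, and changing the positions only shifts degrees in each block. So the family $\mathbf E^r$ does not depend on $x$. For a partial sum of the $V_j$, it is replaced by its image.

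The *numerical data* of $(\beta,x)$ are the positions $x_j$, the ramification indices and residue degrees of the factors of each $\mathbf E^r$, and the record of which factor acts on which line. We call a number *universal* if it is the value at $q_v$ of an element of $\mathbb K$ that depends only on the numerical data at hand. An example is the number of $\mathbf E^r$-stable flags of a given type.

### 2.4. Normalized characters and their constant terms

We treat two cases at once, by means of a function $\vartheta$ on $\mathfrak a_{0+}$.

- In the *multiplicative* case, $\vartheta(Y)=\theta(1+Y)$ on $\mathfrak h$, and $\vartheta=0$ elsewhere.
- In the *additive* case, $\vartheta=\psi_\beta$, and $\mathfrak h$ is to be read as $\mathfrak a_{0+}$.

Let $\chi=\chi_x$ be the average of the $G_x^+$-conjugates of $\vartheta$. In the multiplicative case, (S2) shows that a unique irreducible representation $\eta=\eta_x$ of $G_x^+$ contains $\theta$, and that $\chi(Y)=\operatorname{tr}\eta(1+Y)/\dim\eta$. By Lemma 2.3.1,
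$$(\dim\eta)^2=\prod_{s>0}[\mathbf A_s:\mathbf C_s^{s+}]=q_v^{\,w-\dim\mathbf A_0+\dim\mathbf B_0}.\tag{2.4.1}$$

For $s>0$, let $\Omega_s$ be the set of restrictions to $\mathfrak a_s$ of the conjugates of $\vartheta$. In both cases the following holds.

$(\ast)$ *The elements of $\Omega_s$ that agree with $\vartheta$ on $\mathfrak a_{s+}$ are its conjugates by the $g\in\mathcal Z_s$, and these equal $\vartheta\psi_{\partial g}$.*

This is clear in the additive case. In the multiplicative case it is (S3) if $s<r(\beta)$. If $s\ge r(\beta)$, it follows from the statement for $\gamma$, since $\vartheta=\vartheta_\gamma\psi_c$ on $\mathfrak a_s$ and $\psi_c$ is $G_x^+$-invariant there.

**Lemma 2.4.1.**

1. *The function $\chi$ is invariant under $B\cap G_x$, and $\chi=\chi_\gamma\psi_c$ on $\mathfrak a_{r(\beta)}$.*
2. *If $Y\in\mathfrak a_s$ and $\chi(Y)\ne0$, the image of $Y$ in $\mathbf A_s$ lies in $\mathbf C^{s+}_s$. In the additive case this also holds for $s=0$, with $\chi$ defined on $\mathfrak a_0$ by the same average.*
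3. *Let $x'$ be an $E$-norm with $G_x^+\subseteq G_{x'}^+\subseteq G_x$, and let the characters correspond by transfer. On $\mathfrak a_{0+}(x)$, the function $\chi_{x'}$ is the $G^+_{x'}$-average of $\chi_x$.*

*Proof.* Part (1) follows from (S2). By $(\ast)$ we have $\chi=\chi\psi_{\partial g}$ on $\mathfrak a_s$ for all $g\in\mathcal Z_s$. With Lemma 2.3.1(2), this gives (2). Part (3) is clear in the additive case. In the multiplicative case, (S5) and Mackey's formula show that $\eta_{x'}$ contains $\eta_x$, and Clifford's theorem applies. $\square$

For a flag $\mathcal F$ in $V$, let $\mathfrak q\subseteq A$ be its stabilizer and $\mathfrak n$ the nilradical of $\mathfrak q$. Put $\mathfrak n_r=\mathfrak n\cap\mathfrak a_r$ and
$$\lambda(\mathcal F,r)=\prod_{s\ge r}[\mathbf n_s:\mathbf n_s\cap\mathbf C^{s+}]^{-1}.$$
For $E$-stable flags of a given type, this is a universal power of $q_v$.

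**Proposition 2.4.2.** *Let $0<r\le r(\beta)$.*

1. *If $\mathcal F$ is $E$-stable and $Y\in\mathfrak q\cap\mathfrak a_r$, then*
$$\operatorname{av}_{U\in\mathfrak n_r}\chi(Y+U)=\lambda(\mathcal F,r)\prod_i\chi^{(i)}(Y^{(i)}),$$
*where the superscripts refer to the graded pieces of $\mathcal F$.*
2. *If $\mathcal F$ is $E$-stable, $r<r(\beta)$, and $u$ is a function on $\mathbf A_r$, then*
$$\operatorname{av}_{\mathfrak n_r}(\chi u)=\lambda(\mathcal F,r)\operatorname{av}_{\mathbf n_r\cap\mathbf B}u.$$
3. *If the graded flag of $\mathcal F$ is not $\mathbf E$-stable, then $\chi$ has average $0$ on every coset $Y+\mathfrak n_{r(\beta)}$ with $Y\in\mathfrak q\cap\mathfrak a_{0+}$.*

*Proof.* Call an element of $\Omega_s$ *good* if it takes only the values $0$ and $1$ on $\mathfrak n_s$. If the restriction to $\mathfrak a_s$ of a conjugate of $\vartheta$ is not good, that conjugate has average $0$ on each coset $Y+\mathfrak n_s$ in $\mathfrak q\cap\mathfrak a_{0+}$.

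Suppose $\mathcal F$ is $E$-stable, and split it compatibly with $E$ and $x$. By (S4), $\vartheta$ is good. We claim that the good elements of $\Omega_s$ form one orbit under $Q^+=1+\mathfrak q\cap\mathfrak a_{0+}$.

This is clear for large $s$, and we descend through the jumps of the filtration. By induction and $(\ast)$, a good element is $Q^+$-conjugate to $\vartheta\psi_{\partial g}$ for some $g\in\mathcal Z_s$. Write $g=1+Y'+Y''$, with $Y'\in\mathfrak q$ and $Y''$ in the opposite nilradical. Both $1+Y'$ and $1+Y''$ lie in $\mathcal Z_s$. The character $\psi_{\partial(1+Y')}$ is trivial on $\mathfrak n_s$, so goodness makes $\psi_{\partial(1+Y'')}$ trivial on $\mathfrak n_s\cap\mathfrak h$. The latter character is also trivial on the opposite parabolic subalgebra, hence on all of $\mathfrak h\cap\mathfrak a_s$. So our element is the conjugate of $\vartheta$ by $1+Y'\in Q^+$. This proves the claim.

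By $(\ast)$ and Lemma 2.3.1(2), the elements of $\Omega_s$ that agree with $\vartheta$ on $\mathfrak a_{s+}$ correspond to the characters of $\mathbf h_s/\mathbf C_s^{s+}$. The proportion of good ones among them is $[\mathbf n_s\cap\mathbf h:\mathbf n_s\cap\mathbf C^{s+}]^{-1}$. The proportion of good elements in $\Omega_r$ is the product of these numbers over $s\ge r$. Moreover, (S4) gives
$$\operatorname{av}_{U\in\mathfrak n_r}\vartheta(Y+U)=[\mathfrak n_r:\mathfrak n_r\cap\mathfrak h]^{-1}\prod_i\vartheta^{(i)}(Y^{(i)}).$$
Averaging over $Q^+$ and multiplying by the proportion gives (1).

For (2), we may assume that $u$ is a character. In the last step of the count we now require $u\psi_{\partial g}$ to be trivial on $\mathbf n_r\cap\mathbf h$. This is possible exactly when $u$ is trivial on $\mathbf n_r\cap\mathbf B$, and then it holds in the same proportion as before.

For (3), we must show that $\Omega_{r(\beta)}$ has no good element, or equivalently that $\operatorname{av}_{\mathfrak n_{r(\beta)}}\chi=0$. If the graded flag is not $\mathbf E_\gamma$-stable, this follows by induction from the statement for $\gamma$. Otherwise we conjugate $\mathcal F$ by $G_x^+$ to make it $E_\gamma$-stable, and apply (2) to $\gamma$ and $u=\psi_c$. The result is zero unless $\bar c$ preserves the graded flag. This is excluded, because $\mathbf E=\mathbf E_\gamma[\bar c]$. $\square$

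### 2.5. Descent on the nilpotent cone

Our *test functions* are
$$f(\beta,x,r)=\chi_x\cdot\mathbf 1_{\mathfrak a_r(x)}\quad(0<r\le r(\beta)),\qquad f(0,x,0)=\mathbf 1_{\mathfrak a_0(x)}.$$
They may be multiplicative or additive. We include $r$ in the numerical data.

Fix a decomposition of $V$ into $E$-lines and put $\mathbb D=(n!)^{-2}\mathbb Z$. Cut the space of pairs $(x,r)$ into facets by the hyperplanes
$$x_j-x_{j'}\in\tfrac1{n!}\mathbb Z,\qquad x_j-x_{j'}-r\in\tfrac1{n!}\mathbb Z,\qquad r\in\mathbb D.$$
Write $(x,r)\prec(x',r')$ if $(x,r)$ lies in the closure of the facet of $(x',r')$. Then
$$G_x^+\subseteq G_{x'}^+\subseteq G_{x'}\subseteq G_x,\qquad \mathfrak a_{r+}(x)\subseteq\mathfrak a_{r'}(x')\subseteq\mathfrak a_r(x).$$

Modulo simultaneous translation of the $x_j$, the facets are bounded polytopes. Their vertices have $r\in\mathbb D$, as one sees by adding the defining equations along a cycle of indices. So if $r'\notin\mathbb D$, we can choose $(x,r)\prec(x',r')$ with $r$ equal to either neighbour of $r'$ in $\mathbb D$.

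For an $E$-stable flag $\mathcal F$, split compatibly with $x$, let $x_{\mathcal F}$ be obtained by subtracting $i\varepsilon$ from the positions in the $i$-th piece, with $\varepsilon>0$ small. The images of $\mathfrak a_{r+\varepsilon/2}(x_{\mathcal F})$ and $\mathfrak a_{r-\varepsilon/2}(x_{\mathcal F})$ in $\mathbf A_r$ are $\mathbf n_r$ and $\mathbf q_r$.

**Proposition 2.5.1.** *Let $(x,r)\prec(x',r')$. The following identities hold on nilpotent elements after averaging under $G_x$. The coefficients are universal, and are the same in the multiplicative and additive cases.*

1. *Suppose $0<r'\le r\le r(\beta)$. If $r<r(\beta)$, put $\gamma=\beta$ and $c=0$. Otherwise choose $\gamma$ as in (S1) for $x$. Then*
$$f(\beta,x',r')=\sum_{\mathcal F}a_{\mathcal F}\,f(\gamma,x_{\mathcal F},r+\varepsilon/2),$$
*the sum being over types of $E_\gamma$-stable flags.*
2. *Suppose $\beta=0$ and $0\le r\le r'$. Then*
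$$f(0,x',r')=\sum_{\mathcal F}a'_{\mathcal F}\,f(0,x_{\mathcal F},\max(r-\varepsilon/2,0)).$$

*Proof.* (1) Let $u$ be the function on $\mathbf A_r$ equal to $\psi_c$ on the image of $\mathfrak a_{r'}(x')$ and to $0$ elsewhere. By Lemma 2.4.1, $f(\beta,x',r')$ has the same $G_x$-average as $\chi_\gamma u$. By the same lemma, this average depends on nilpotent elements only on the $(\mathbf B_\gamma)_0^\times$-average of $u$ on the nilpotent cone of $(\mathbf B_\gamma)_r$.

An orbit in this cone is determined by the type of the flag $(\ker Y^i)_i$. If $Y\in\mathbf n_r(\mathcal F)$, then $\mathcal F_i\subseteq\ker Y^i$. By triangularity, the averages of the functions $\mathbf 1_{\mathbf n_r(\mathcal F)}$, for $\mathcal F$ running over the types of kernel flags, form a basis of the invariant functions on the cone. The function $\mathbf 1_{\mathbf n_r(\mathcal F)}$ is the function $u$ attached to $f(\gamma,x_{\mathcal F},r+\varepsilon/2)$. Expanding in this basis gives the identity.

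To show that the $a_{\mathcal F}$ are universal, it suffices to show that the sums
$$\sum_{\mathcal F}\operatorname{av}_{\mathbf n_r(\mathcal F)\cap\mathbf B_\gamma}u,\tag{2.5.1}$$
over the $\mathbf E_\gamma$-stable graded flags of a given type, are universal. Indeed, applied to $u$ and to the basis functions, these sums give a linear system for the $a_{\mathcal F}$. Up to universal non-zero factors, its matrix is the Gram matrix of the basis. The Gram determinant vanishes at no prime power, since $\mathbf B_\gamma$ has an analogue over every finite field.

For an arbitrary graded flag $\mathcal F$, choose a lift and put $I(\mathcal F)=\operatorname{av}_{\mathfrak n_r}(\chi_\gamma u)$. By Proposition 2.4.2 for $\gamma$, this vanishes unless $\mathcal F$ is $\mathbf E_\gamma$-stable. In that case it is $\lambda(\mathcal F,r)$ times the summand of (2.5.1).

By Lemma 2.4.1(3), the average of $I$ over a $G_{x'}^+$-orbit is $\operatorname{av}_{\mathfrak n_r}f(\beta,x',r')$. These orbits correspond to the graded flags for $x'$, and their cardinalities are universal. By Proposition 2.4.2 for $(\beta,x',r')$, the average vanishes unless the graded flag for $x'$ is $\mathbf E$-stable, and is then a universal function of its type.

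Finally, the $\mathbf E_\gamma$-stable flags in one orbit all have the same type. They have the same limit under the cocharacter $x'-x$, and this cocharacter commutes with $\mathbf E_\gamma\subseteq\mathbf E$. Summing over orbits shows that (2.5.1) is universal.

(2) The same argument, with $\chi=1$, expands $u$ in the averages of the $\mathbf 1_{\mathbf n_r(\mathcal F)}$. It remains to express these through the $\mathbf 1_{\mathbf q_r(\mathcal F)}$.

For nilpotent $Y\in\mathbf A_r$, consider the lattice of $Y$-stable graded $\mathbf F$-subspaces of $\mathbf V$. Its Möbius invariant is $0$ if $Y\ne0$, and is a universal power of $q_v$, up to sign, if $Y=0$. It is also the alternating count of $Y$-stable flags. Apply this to each graded piece of a $Y$-stable flag. It expresses the number of flags of a given type with $Y\in\mathbf n_r(\mathcal F)$ through the numbers of flags with $Y\in\mathbf q_r(\mathcal F)$. $\square$

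### 2.6. The types attached to $\mathfrak R$

As in [Y4, §2.2], $\mathfrak R$ defines an inertial class $\mathfrak R_v$ of representations of the Weil group of $F$. It is given by irreducible representations $\phi_j$, no two of which differ by an unramified twist, with Jordan partitions $\nu_j$. By (S6), choose $(\beta,\theta)$ having the endo-parameter of the corresponding supercuspidal support. If $\phi_j$ has endo-class $\Theta_i$, write $\dim\phi_j=l_j[E_i:F]$.

**Proposition 2.6.1.** *The numerical type of $\mathfrak R$ determines the numerical data of $\beta$, and the pairs $(l_j,\nu_j)$ belonging to each $E_i$. Restricting $\mathfrak R_v$ to an unramified extension $F'$ replaces the data of $\beta$ by those of $\beta\otimes F'$. Moreover $w=\operatorname{Sw}(\mathfrak R_v\otimes\mathfrak R_v^\vee)$.*

*Proof.* By (S2) and (S6), the factors of $\mathbf E^{s+}$ correspond to the distinct truncations of the $\Theta_i$ to levels $>s$. They have the same ramification indices and residue degrees. Restriction to $F'$ corresponds to tame lifting of endo-classes [BH2, §6]. Lifting commutes with truncation, and the lifts of a class correspond to the factors of the scalar extension of its field [BH1, §9]. So $\mathbf E^s$ is replaced by $\mathbf E^s\otimes\Bbbk'$, which proves the second claim.

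For the first claim we may therefore work over a large $F'$, keeping track of the Frobenius action. The $\phi_j$ are then irreducible on inertia. We use the following theorem of Bushnell and Henniart [BH3, §§4–5]. If $\sigma,\sigma'$ have endo-classes $\Theta,\Theta'$, then
$$\operatorname{sw}(\sigma,\sigma')=\Phi(\operatorname{dist}(\Theta,\Theta')),\qquad\Phi(y)=y+\int_y^\infty\Big(1-\frac1{\deg_s\Theta}\Big)ds.$$
Here $\deg_s\Theta$ is the degree of the truncation to levels $>s$, and $\operatorname{dist}$ is the least $s$ at which the truncations agree.

Any $\sigma''$ at distance at most $s$ from $\sigma$ has dimension at least $\deg_s\Theta$, and an approximation $\theta_\gamma$ gives equality. So $D_\sigma(\Phi(s))=\deg_s\Theta$. Thus $\Phi^{-1}$ has derivative $D_\sigma$ and is the identity near infinity. It follows that $D_\sigma$ determines $\Phi$ and all the degrees. The numbers $\operatorname{sw}(\sigma,\sigma')$ then determine all the distances. The $l_j$ are read off from dimensions and the lengths of Frobenius orbits.

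Summing the displayed formula over all pairs of constituents gives the formula for $w$. $\square$

**Lemma 2.6.2.** *If an irreducible representation $\pi$ of $GL(V)$ contains a semisimple character $\theta$, then its supercuspidal support has the endo-parameter of $\theta$.*

*Proof.* Embed $\pi$ in a representation induced from a supercuspidal one. By Mackey's formula and Proposition 2.4.2, the supercuspidal factors contain the restrictions of $\theta$ to the graded pieces of an $E$-stable flag. So it suffices to show that $E$ is a field when $\pi$ is supercuspidal.

If it is not, then $B^\times$ lies in the Levi factor of a proper parabolic subgroup $LN$. Let $e_\theta$ be the projector onto the $\theta$-isotypic part. The function $\operatorname{tr}(e_\theta\pi(g))$ is supported on $(1+\mathfrak j)L(1+\mathfrak j)$. By the Iwahori decomposition, this set meets $N$ in $N\cap(1+\mathfrak j)$. The integral of the function over $N$ is therefore a positive multiple of $\dim(e_\theta\pi)^{N\cap(1+\mathfrak j)}$. This is non-zero by (S2) and (S4), contradicting cuspidality. $\square$

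Identify $\mathcal O_F^n$ with $\bigoplus\mathcal O_{E_i}^{m_i}$ and put $K=GL_n(\mathcal O_F)$. Let $x^0$ be the $E$-norm with all positions $0$. Let $x^1$ be obtained from it by shifting the $V^i$ by small distinct amounts. For both norms,
$$\overline B:=\mathbf B_0^\times=\prod_iGL_{m_i}(\Bbbk_i),$$
where $\Bbbk_i$ is the residue field of $E_i$.

Let $u$ be an invariant function on the nilpotent cone of $\mathbf B_0$. Expand it, as in Proposition 2.5.1, in the averages of the $\mathbf 1_{\mathbf n_0(\mathcal F)}$, with coefficients $a_{\mathcal F}$. Let $\Psi(u)$ be the $K$-average of
$$\sum_{\mathcal F}a_{\mathcal F}\,f(\beta,x^1_{\mathcal F},0+).$$
It has a multiplicative version $\Psi^\times$ and an additive version $\Psi^+$. For a reductive subgroup $Z\subseteq\overline B$, with dimension taken over $\Bbbk$, put
$$C(Z)=q_v^{(w-n^2+\dim Z)/2}\,|GL_n(\Bbbk)|/|Z|.$$

Choose a $\beta$-extension $\kappa_i$ of the simple character on $V^i$ [BK, §5.2]. Let $\mathsf K_i(\pi)=\operatorname{Hom}_{1+\mathfrak j_i}(\kappa_i,\pi)$, which is a representation of $GL_{m_i}(\Bbbk_i)$.

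**Proposition 2.6.3.** *To each representation $\rho$ of $\overline B$ one can attach, additively, a representation $\Lambda(\rho)$ of $K$ with the following properties.*

1. *Let $\pi$ be irreducible. If it has the endo-parameter of $\theta$, write it as the parabolic induction of $\bigotimes\pi_i$ from $L=\prod GL(V^i)$, with $\pi_i$ supported on the endo-class $\Theta_i$. Then*
$$\operatorname{Hom}_K(\Lambda(\rho),\pi)=\operatorname{Hom}_{\overline B}\Big(\rho,\bigotimes_i\mathsf K_i(\pi_i)\Big).$$
*For other $\pi$ the left side is zero.*
2. *Put $u_\rho(Y)=\operatorname{tr}\rho(1+Y)$. For integral nilpotent $Y$,*
$$\operatorname{tr}\Lambda(\rho)(1+Y)=C(\overline B)\,\Psi^\times(u_\rho)(Y).$$

*Proof.* Take $x=x^1$, so that $G_x=(L\cap G_x)G_x^+$. Let $P=LN$ be a parabolic subgroup, put $N^+=N\cap G_x^+$, and let $\eta_L$ be the analogue of $\eta$ for $L$. By Proposition 2.4.2, $\eta^{N^+}$ is a non-zero multiple of $\eta_L$. By (2.4.1), the multiplicities for $P$ and its opposite have product $1$. Hence $\eta^{N^+}=\eta_L$.

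The stabilizer of $\eta$ in $G_x$ is $\widetilde G=(B\cap G_x)G_x^+$. The $\kappa_i$ induce an extension $\tilde\eta_L$ of $\eta_L$ to $\widetilde G\cap L$. By Frobenius reciprocity, the $\eta$-isotypic part $\tilde\eta$ of $\operatorname{Ind}_{\widetilde G\cap P}^{\widetilde G}\tilde\eta_L$ extends $\eta$, and $\tilde\eta^{N^+}=\tilde\eta_L$. We put
$$\Lambda(\rho)=\operatorname{Ind}_{\widetilde G}^K(\tilde\eta\otimes\rho).$$

The last claim of (1) is Lemma 2.6.2. For the first claim, apply Mackey's formula to the induced representation $\pi$. By Proposition 2.4.2 and Lemma 2.6.2, only the $\widetilde G$-orbit of the flag of $P$ contributes. Its contribution is $\operatorname{Hom}_{\widetilde G\cap L}(\tilde\eta_L\otimes\rho,\bigotimes\pi_i)$, as required.

Both sides of (2) depend only on the restriction of $u_\rho$ to nilpotent elements. So we may take $\rho=\operatorname{Ind}_U^{\overline B}1$, where $U$ is the unipotent radical attached to a kernel flag $\mathcal F$. Let $\widetilde U$ be its inverse image in $\widetilde G$, and put $x'=x_{\mathcal F}$.

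The defining property of $\beta$-extensions [BK, §§5.1–5.2] says that $\eta_{L,x'}$ is induced from the restriction of $\tilde\eta_L$ to $\widetilde U\cap L$. By Proposition 2.4.2, $\eta_{x'}$ embeds in the representation induced from $\eta_{L,x'}$ on $P\cap G_{x'}^+$. The $\eta$-isotypic part of this induced representation is $\tilde\eta|_{\widetilde U}$. Since $\eta_{x'}$ contains $\eta$, Clifford theory gives $\eta_{x'}=\operatorname{Ind}_{\widetilde U}^{G_{x'}^+}\tilde\eta$.

Hence $\Lambda(\rho)$ is induced from $\eta_{x'}$, and its normalized character is the $K$-average of $f(\beta,x',0+)$. Finally, $\dim\Lambda(\rho)=C(\overline B)\dim\rho$ by (2.4.1). $\square$

We recall the properties of $\mathsf K_i$ from [SZ, §§5–6]. It is exact and compatible with parabolic induction. It matches inertial classes of supercuspidal representations of endo-class $\Theta_i$ with cuspidal representations of the groups $GL_l(\Bbbk_i)$. It sends essentially square-integrable representations to generalized Steinberg representations.

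Thus $\mathfrak R_v$ determines a Harish-Chandra series of $\overline B$. Virtual representations in this series are labelled by symmetric functions, with one tensor factor for each $\phi_j$. The generic representations in the class $\mathfrak R_v$ are sent to the product of elementary functions $\bigotimes e_{\nu_j}$.

Let $(e_\nu^\vee)$ be the basis dual to $(e_\nu)$, and put $\rho_v=\bigotimes e^\vee_{\nu_j}$. By Proposition 2.6.3, *the multiplicity of $\Lambda(\rho_v)$ in a generic irreducible $\pi$ is $1$ if $\pi$ is in the class $\mathfrak R_v$, and $0$ otherwise.*

## 3. The Arthur–Selberg trace formula

### 3.1. Notation

From now on $F=\mathbb F_q(X)$, $G=GL_n$ and $\mathfrak g=\mathfrak{gl}_n$. Let $\mathbb A$ be the ring of adèles and $\mathcal O$ the ring of integral adèles.

A *base point* is a family $x=(x_v)$ of norms, equal to the norm of $\mathcal O_v^n$ for $v\notin S$. For $g\in G(\mathbb A)$, the family $gx$ gives each subspace of $F^n$ a parabolic degree. Let $H_P^x(g)$ list the degrees of the graded pieces of the flag of a standard parabolic subgroup $P$, and let $|P|$ be the number of pieces. We give volume $1$ to $\prod G_{x_v}$ and to $\mathfrak n_P(F)\backslash\mathfrak n_P(\mathbb A)$. The functions $\tau_P$, $\hat\tau_P^Q$ and $\Gamma_P$ are those of Arthur [Ar, §2].

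For $f\in C_c^\infty(\mathfrak g(\mathbb A))$ and a monic polynomial $\mathfrak o\in\mathbb F_q[t]$ of degree $n$, put
$$k_P(g)=\sum_{Y}\int_{\mathfrak n_P(\mathbb A)}f(g^{-1}(Y+U)g)\,dU,$$
$$k^Q(g)=\sum_{P\subseteq Q}(-1)^{|P|-|Q|}\sum_{\delta\in P(F)\backslash Q(F)}\hat\tau_P^Q(H_P^x(\delta g))\,k_P(\delta g).$$
The first sum is over the $Y\in\mathfrak m_P(F)$ with characteristic polynomial $\mathfrak o$. Let $J_{\mathfrak o}^e(f;x)$ be the integral of $k^G$ over the part of $G(F)\backslash G(\mathbb A)$ of degree $e$. It is unchanged by averaging $f$ under $\prod G_{x_v}$.

For $\mathfrak o=t^n$ we write $J^e_{\rm nil}$. It depends only on the restriction of $f$ to nilpotent elements. We omit $x$ when it is the standard lattice at all places.

We use the following facts for the standard base point; see [L1, Chapter V], [Ch] and [Y2]. The function $k^G$ has compact support in each degree. Call a bundle $\mathcal E$ of degree $e$ *$T$-semistable* if every subbundle of rank $i$ has degree at most $ie/n+Ti(n-i)$. For $G(\mathcal O)$-invariant $f$, consider
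$$\sum_{\mathcal E\ T\text{-semistable}}\frac{k_G(\mathcal E)}{|\operatorname{Aut}\mathcal E|}.\tag{3.1.1}$$
For large and divisible $T$, this is a polynomial in $T$ with constant term $J_{\mathfrak o}^e(f)$. Also, if $P\neq G$ and $V$ is a periodic function of $H$, then $\sum_H\Gamma_P(H,T)V(H)$ is such a polynomial, with constant term $0$.

### 3.2. Evaluation of the geometric side

**Lemma 3.2.1.** *Suppose that each term of (3.1.1) is written, independently of $T$, as a weighted sum over filtrations of $\mathcal E$. Suppose that the graded pieces have strictly decreasing slopes, and satisfy $\mu_{\max}-\mu_{\min}\le C$ for a fixed $C$. Let $V(P,H)$ be the total weight of the filtered bundles with ranks $P$ and degrees $H$. If $V(P,H)$ is periodic in $H$, then the constant term of (3.1.1) is $V(G,e)$.*

*Proof.* The polygon of the filtration lies below the Harder–Narasimhan polygon. If two consecutive slopes of the filtration differ by more than $2C$, that step belongs to the Harder–Narasimhan filtration. So the two polygons agree wherever the Harder–Narasimhan slopes jump by more than $2nC$.

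If $\mathcal E$ is not $T$-semistable, these slopes jump by at least $2T$ at a rank where the bound is most exceeded. Hence, for $T>nC$, the bundle is $T$-semistable exactly when the polygon of the filtration satisfies the bound. This is the condition $\Gamma_P(H,T)=1$. So (3.1.1) equals $\sum_{P,H}\Gamma_P(H,T)V(P,H)$. $\square$

A *parabolic bundle* is a bundle with flags in its fibres along $S$. Call it *isoclinic* if all its indecomposable summands have the same slope, computed without weights. For a given rank, degree and type of flags, put
$$I=\sum_{\mathcal E\text{ isoclinic}}\frac{|\{\text{nilpotent endomorphisms of }\mathcal E\}|}{|\operatorname{Aut}\mathcal E|}.\tag{3.2.1}$$
The next proposition adapts results of [Ch] and [Y1].

**Proposition 3.2.2.**

1. *If $f$ is supported in $\mathfrak g(\mathcal O)$ and $(e,n)=1$, then $J_{\mathfrak o}^e(f)=0$ unless $\mathfrak o=(t-a)^n$ with $a\in\mathbb F_q$.*
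2. *If $G_{x_v}\subseteq K_v=G(\mathcal O_v)$ for all $v$, then $\prod_v[K_v:G_{x_v}]\cdot J^e_{\rm nil}\big(\bigotimes_v\mathbf 1_{\mathfrak a_0(x_v)}\big)$ is the number (3.2.1) for the corresponding type of flags.*

*Proof.* (1) Suppose $\mathfrak o$ is a power of an irreducible polynomial of degree $m>1$. A bundle with such an endomorphism carries an action of $\mathbb F_{q^m}$, so $m$ divides $n$ and $e$. Hence (3.1.1) is zero.

Suppose next that $\mathfrak o$ is a product of two coprime non-constant factors. Then each pair $(\mathcal E,Y)$ splits canonically into two summands. On block diagonal elements, $f$ is a sum of products $f_1\otimes f_2$. To each summand apply Langlands' inversion formula
$$k_G(g)=\sum_P\sum_{\delta\in P(F)\backslash G(F)}\tau_P(H_P(\delta g))\,k^P(\delta g),$$
and merge the two resulting filtrations according to slope. The graded pieces are bounded, because the truncated kernels of Levi subgroups have compact support. The weights are periodic, by tensoring with line bundles. So Lemma 3.2.1 applies. We have $V(G,e)=0$, since the two summands cannot have the same slope.

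(2) After multiplication by the indices, (3.1.1) is the sum of the terms of (3.2.1) over all parabolic bundles with $T$-semistable underlying bundle. Group the indecomposable summands by slope. They have bounded $\mu_{\max}-\mu_{\min}$, by Serre duality. Each term depends only on the semisimple quotient of the endomorphism algebra, so it is multiplicative over the slopes. Lemma 3.2.1 applies again. $\square$

### 3.3. Expressing $N_1(\mathfrak R)$ by a nilpotent integral

In tensor products of local functions, the factor at $v\notin S$ is always $\mathbf 1_{\mathfrak g(\mathcal O_v)}$.

**Proposition 3.3.1.** *Let $\mathfrak R$ be generic and $(e,n)=1$. For each $v\in S$, let $\rho'_v$ be a virtual representation in the Harish-Chandra series of $\mathfrak R_v$. Then*
$$(q-1)\,J^e_{\rm nil}\Big(\bigotimes_vC(\overline B_v)\Psi^\times(u_{\rho'_v})\Big)$$
*is the sum of the multiplicities of $\Lambda=\bigotimes\Lambda(\rho'_v)$ in the cuspidal automorphic representations, taken up to twists by characters of the degree. For $\rho'_v=\rho_v$ it equals $N_1(\mathfrak R)$.*

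*Proof.* The spectral part of the argument is that of [Y4, §§2.4 and 3.3]. By linearity we may assume that the $\rho'_v$ are irreducible.

Suppose a function on $G(F)\backslash G(\mathbb A)$ transforms under a constituent of $\Lambda$ and is not cuspidal. A minimal non-zero constant term gives a cuspidal representation of a proper Levi subgroup whose induction contains that constituent. By Proposition 2.6.3 and [L2], we obtain a reducible local system with the semisimplified local monodromies of $\mathfrak R$. This contradicts genericity.

For the same reason, no cuspidal representation containing such a constituent is fixed by a non-trivial twist [Y1, Proposition 2.1.3]. So each class of twists contributes exactly once in degree $e$. The sum of multiplicities is therefore the finite sum $\sum_{\deg\mathcal E=e}\dim\Lambda^{\operatorname{Aut}\mathcal E}$.

Regard $f=\operatorname{tr}\Lambda$ as a function on $\mathfrak g(\mathbb A)$ supported in $G(\mathcal O)$. For large $T$, the finite sum is (3.1.1) summed over all $\mathfrak o$. So it equals $\sum_{\mathfrak o}J^e_{\mathfrak o}(f)$. By Proposition 3.2.2, only the polynomials $(t-a)^n$ with $a\in\mathbb F_q^\times$ contribute. Their contributions are equal, because the condition on determinants makes $\mathbb F_q^\times$ act trivially on $\Lambda$ (see [Y4, §2.4]).

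Now apply Proposition 2.6.3(2). The last claim follows from the Langlands correspondence, since local components of cuspidal representations are generic. $\square$

### 3.4. Reduction to parabolic bundles

**Theorem 3.4.1.** *Let $f=\bigotimes_vf(\beta_v,x_v,r_v)$, each factor being multiplicative or additive. Then $J^e_{\rm nil}(f;x)$ is a polynomial, with coefficients in $\mathbb K$, in the numbers (3.2.1) of rank at most $n$. This polynomial depends only on $e$, the degrees of the points of $S$, and the numerical data. The same holds for any base point fixed by $\prod G_{x_v}$, whose positions are then included in the data.*

*Proof.* We use induction on $n$. The case $n=1$ is immediate. Call a quantity *computable* if it is given by such a polynomial.

*Step 1: changing the base point.* Let $f$ be attached to a base point $x'$, and let $x$ be a base point fixed by $G_{x'}=\prod G_{x'_v}$. Average $f$ under $G_{x'}$. The difference $T_\omega=H_Q^{x'}-H_Q^x$ is constant on each of the finitely many double cosets $\omega\in Q(\mathbb A)\backslash G(\mathbb A)/G_{x'}$. Insert Arthur's identity
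$$\hat\tau_P(H-T)=\sum_{Q\supseteq P}(-1)^{|Q|-1}\hat\tau_P^Q(H)\,\Gamma_Q(H,T)$$
in the definition of $J^e_{\rm nil}(f;x)$, and unfold. This gives
$$[G_x:G_{x'}]\,J^e_{\rm nil}(f;x)=\sum_Q\sum_\omega\sum_H\Gamma_Q(H,T_\omega)\,J_{\rm nil}^{M_Q,H}(f_\omega;x').\tag{3.4.1}$$

Here $H$ runs over the lists of $x'$-degrees whose total corresponds to $e$. The sum is finite, since $\Gamma_Q(\cdot,T)$ has compact support. The last factor is the nilpotent integral for the graded pieces of a flag in $\omega$, with their induced norms. For such a flag,
$$f_\omega(Y)=\operatorname{av}_{U\in\mathfrak n(\mathbb A)\cap\prod_v\mathfrak a_0(x'_v)}f(Y+U).$$
The same unfolding, started from the standard base point, proves convergence for all base points.

At each $v\in S$, averaging under $G_{x'_v}$ amounts to averaging over the graded flags in $\omega$. By Proposition 2.4.2, only the $\mathbf E$-stable ones contribute. Each contributes a universal multiple of a product of test functions of smaller rank, up to a conjugation fixing the base point. The numbers of these flags are universal, and $T_\omega$ depends only on the positions and on the graded dimensions of the flags.

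By induction, the terms of (3.4.1) with $Q\ne G$ are computable. So the integral for the base point $x$ is computable if and only if the integral for $x'$ is.

*Step 2: raising the level.* Fix $v\in S$, with factor $f(\beta,x',r')$ and $\beta$ not scalar. Let $r$ be the least element of $\mathbb D$ with $r\ge r'$. Then $r\le r(\beta)$. Choose $(x,r)\prec(x',r')$, in a way depending only on the numerical data.

Move the base point from $x'$ to $x$, apply Proposition 2.5.1(1), and move the base point to $x_{\mathcal F}$ in each term. We are reduced to test functions of level greater than $r$.

After a number of steps bounded in terms of the numerical data, we have $\mathbf E=\mathbf F$, so that $\beta$ is scalar. The factor at $v$ then equals $\mathbf 1_{\mathfrak a_r(x)}$ on nilpotent elements, and we may take $\beta=0$.

*Step 3: lowering the level.* Argue in the same way with Proposition 2.5.1(2), taking for $r$ the greatest element of $\mathbb D$ with $r\le r'$. After finitely many steps the level is $0$.

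Having done this at every $v\in S$, we have $f=\bigotimes\mathbf 1_{\mathfrak a_0(x_v)}$. Move the base point to a lattice and apply Proposition 3.2.2(2). $\square$

## 4. Hitchin moduli spaces

### 4.1. Polar parts

A *polar datum* $o$ consists, for each $v\in S$, of:

- a semisimple pair $(\beta_v,x_v^0)$, with $x_v^0$ as in §2.6;
- an $E$-stable flag $\mathcal F_v$, which gives the norm $x_v=(x^0_v)_{\mathcal F_v}$;
- an element $t_v\in\mathfrak a_0(x_v)$.

Let $\bar t_v\in\mathbf B_0(x_v)$ represent the character $\psi_{t_v}$ of $\mathbf B_0(x_v)$. We require $\bar t_v$ to be semisimple, and let $Z_v$ be its centralizer in $\mathbf B_0(x_v)^\times$. Put $b_v=\beta_v+t_v$. We also require
$$\sum_{v\in S}\operatorname{Tr}_{\Bbbk_v/\mathbb F_q}\operatorname{res}\big(\operatorname{tr}(b_v)\,d\varpi_v/\varpi_v\big)=0.\tag{4.1.1}$$

Consider parabolic bundles with flags of type $G_{x_v}\subseteq K_v$, equipped with a meromorphic Higgs field $\varphi$ that is regular outside $S$. We say that $\varphi$ has *polar part $o$* if, at each $v\in S$ and in some trivialization respecting the flag,
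$$\varphi\in(b_v+\mathfrak a_{0+}(x_v))\,d\varpi_v/\varpi_v.$$

For $(e,n)=1$, let $\mathfrak M^e(o)$ classify those of degree $e$ whose underlying Higgs bundle is stable. It is a locally closed subscheme of a flag bundle over Nitsure's moduli space [Ni]. Polar data are preserved by extension of $\mathbb F_q$, since semisimple strata are preserved by unramified extension of scalars ([BH1], [Sk, §4]).

**Definition 4.1.1.** Let $\mathfrak R$ be semisimple. We call $o$ *similar* to $\mathfrak R$ if two conditions hold at each $v$. First, $\beta_v$ has the numerical data attached to $\mathfrak R_v$. Second, the factor of $Z_v$ in $GL_{m_i}(\Bbbk_i)$ is $\prod_jGL_{|\nu_j|}(\Bbbk_{i,l_j})$. The product is over the $\phi_j$ belonging to $E_i$, and $\Bbbk_{i,l}$ is the extension of $\Bbbk_i$ of degree $l$.

For any $\beta_v$ and any flags, we can satisfy (4.1.1) with all $\bar t_v$ central. Indeed, choose $t_v$ block diagonal and identical on all lines over the same $E_i$, so that the trace of $b_v$ on each line has no constant term. This is possible because the trace maps a hereditary order onto $\mathcal O_v$. In particular, a similar $o$ exists whenever all $l_j=1$.

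### 4.2. Smoothness and number of points

Put
$$d(o)=2+n^2(2g-2)+\sum_{v\in S}\deg v\,(n^2+w_v-\dim Z_v).$$
Let $\mathfrak p_v\subseteq\mathbf B_0(x^0_v)$ be the stabilizer of $\mathcal F_v$, and let $u_v$ be the $\overline B_v$-average of $\psi_{t_v}\mathbf 1_{\mathfrak p_v}$.

**Theorem 4.2.1.** *The scheme $\mathfrak M^e(o)$ is empty or smooth of pure dimension $d(o)$, and*
$$q^{-d(o)/2}\,|\mathfrak M^e(o)(\mathbb F_q)|=(q-1)\,J^e_{\rm nil}\Big(\bigotimes_vC(Z_v)\Psi^+(u_v)\Big).$$

*Proof.* Graded objects are taken with respect to $x_v$. Let $O_v$ be the $G_{x_v}$-orbit of $b_v$ modulo $\mathfrak a_{0+}$. By Lemma 2.3.1, the $G^+_{x_v}$-orbit has $q_v^{w_v}$ elements. The argument of Lemma 2.3.1(1), with $t_v$ in place of $c$, shows that the stabilizer has image $Z_v$ in $\mathbf A_0^\times$. Hence
$$|O_v|=q_v^{w_v}\,|\mathbf A_0^\times|/|Z_v|.\tag{4.2.1}$$
The stabilizer is the unit group of an algebra, so it is smooth and connected. Thus $O_v$ is the set of rational points of a smooth orbit, of dimension $w_v+\dim\mathbf A_0-\dim Z_v$ over $\Bbbk_v$.

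*Smoothness.* Let $\mathfrak B$ be the stack of bundles trivialized along a large multiple of $S$. Let $\mathcal G$ be the image of $\prod_{v\in S}G_{x_v}$ in the group of changes of trivialization. Our Higgs fields are cotangent vectors to $\mathfrak B$, and the polar part is the moment map for $\mathcal G$. The stable ones form a bounded family, so they lie over an open part of $\mathfrak B$ which is a smooth algebraic space.

At a stable point the stabilizer consists of scalars. The moment map is therefore a submersion onto the hyperplane (4.1.1), and $\mathcal G/\mathbb G_m$ acts freely. So $\mathfrak M^e(o)$ is smooth, of dimension
$$2\dim\mathfrak B-2(\dim\mathcal G-1)+\sum_v\deg v\,\dim O_v.$$
This equals $d(o)$, because $\dim\mathfrak B-\dim\mathcal G=n^2(g-1)+\sum_v\deg v\,\epsilon_v$, where $\epsilon_v=(n^2-\dim\mathbf A_0)/2$.

*Number of points.* Let $f$ be the $G(\mathcal O)$-average of $\bigotimes\psi_{b_v}\mathbf 1_{\mathfrak a_0(x_v)}$. By Lemma 2.4.1(2), applied at $x_v^0$ with $s=0$, we have $f=\bigotimes\Psi^+(u_v)$ on nilpotent elements. By (4.1.1), $f$ is invariant under translation by constant scalars. So Proposition 3.2.2 gives $\sum_{\mathfrak o}J^e_{\mathfrak o}(f)=qJ^e_{\rm nil}(f)$.

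Let $\xi(\varphi)$ be the number of systems of flags for which $\varphi$ has polar part $o$. Serre duality for the sheaf of parabolic endomorphisms gives, for every bundle $\mathcal E$,
$$\sum_{Y\in\operatorname{End}\mathcal E}f(Y)=c_0\sum_\varphi\xi(\varphi),\qquad c_0=q^{n^2(1-g)}\prod_v\frac{q_v^{-\epsilon_v}}{[K_v:G_{x_v}]\,|O_v|}.$$
By (4.2.1),
$$c_0=q^{n^2(1-g)}\prod_v\frac{|Z_v|}{q_v^{w_v}\,|GL_n(\Bbbk_v)|}.$$

We apply Lemma 3.2.1, summed over $\mathfrak o$, to the Harder–Narasimhan filtration of $(\mathcal E,\varphi)$. Semistable Higgs bundles with bounded poles have bounded $\mu_{\max}-\mu_{\min}$ [Ni]. It remains to check periodicity.

Fix the first step $(\mathcal E',\varphi')$ and the quotient $(\mathcal E'',\varphi'')$, and put $\varphi_0=\varphi'\oplus\varphi''$. The weight of their extensions is
$$\frac1{\operatorname{vol}(\mathfrak l)}\int_{\mathfrak n(F)\backslash\mathfrak n(\mathbb A)}\ \sum_{U\in\mathfrak n(F)\otimes\Omega^1_F}\xi(\varphi_0+U+[\varphi_0,Y])\,dY,$$
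where $\mathfrak l\subseteq\mathfrak n(\mathbb A)$ is the lattice of integral maps from $\mathcal E''$ to $\mathcal E'$. Apply Poisson summation in $U$. Since $\xi$ is invariant under adding regular Higgs fields, the dual variable lies in $\operatorname{Hom}(\mathcal E',\mathcal E'')$. The integral over $Y$ keeps only the maps commuting with the Higgs fields, and by the slope condition the only such map is $0$.

So the weight is the normalized constant term of $\xi$ at $\varphi_0$. This constant term has the same invariance property, and we can iterate. It follows that $V(P,H)$ is a sum over semistable graded pieces, unchanged by tensoring each piece with a line bundle.

Lemma 3.2.1 now gives $qJ^e_{\rm nil}(f)=c_0|\mathfrak M^e(o)(\mathbb F_q)|/(q-1)$. Finally, $q^{-1}c_0\prod_vC(Z_v)=q^{-d(o)/2}$. $\square$

## 5. Proof of the main results

### 5.1. Proof of Theorem 1.2

By base change we may take $k=1$. We use Green's description of the characters of finite general linear groups. On unipotent elements, the factor of $\rho_v$ on $GL_{m_i}(\Bbbk_i)$ has the same character as the virtual unipotent representation labelled by
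$$\prod_j(-1)^{|\nu_j|(l_j-1)}\,e^\vee_{\nu_j}[p_{l_j}].\tag{5.1.1}$$
Here $[p_l]$ denotes plethysm with a power sum. The complete symmetric function $h_\mu$ labels the permutation representation on flags of type $\mu$.

So $u_{\rho_v}$ is a universal combination of the basis used to define $\Psi$. By Propositions 2.6.1 and 3.3.1 and Theorem 3.4.1, $N_1(\mathfrak R)$ is a polynomial over $\mathbb K$ in the numbers (3.2.1), and this polynomial depends only on the numerical type. This proves (1).

Let $\mathsf A_\lambda$ count the absolutely indecomposable parabolic bundles of class $\lambda$. For classes of a fixed slope, Schiffmann's formula [Sc, §2] reads
$$\sum_\lambda I_\lambda z^\lambda=\exp\Big(\sum_{l\ge1}\sum_{\lambda\neq0}\frac{\mathsf A_\lambda(\mathbb F_{q^l})}{l(q^l-1)}z^{l\lambda}\Big).$$
When $S\subseteq X(\mathbb F_q)$, Mellit [Me, §7] shows that $\mathsf A_\lambda$ is a Laurent polynomial in $q$ and the $\alpha_i$, depending only on $g$ and $\lambda$. Since $\alpha_i^{-1}=\alpha_{i\pm g}/q$, this proves (2). $\square$

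### 5.2. Comparison of the two nilpotent integrals

By Theorem 3.4.1, we may replace $\Psi^\times$ by $\Psi^+$ in Proposition 3.3.1. We may also replace each $\beta_v$ by any element with the same numerical data.

Suppose that $\mathfrak R$ is semisimple and $o$ is similar to it. On unipotent elements, $\rho_v$ agrees up to sign with the Lusztig induction of the trivial character of $Z_v$. For general linear groups in any characteristic, the Fourier transform commutes with Lusztig induction [Le]. On nilpotent elements this gives
$$u_{\rho_v}=[\overline B_v:Z_v]_{p'}\,u_v.$$
Since $C(\overline B_v)[\overline B_v:Z_v]_{p'}=C(Z_v)$, Theorem 4.2.1 yields $N_1(\mathfrak R)=q^{-d(o)/2}|\mathfrak M^e(o)(\mathbb F_q)|$.

By Proposition 2.6.1, $d(o)=d$, and similarity is preserved by base change. This proves Theorem 1.3, apart from irreducibility.

Now let $\mathfrak R$ be any generic family. Let $\mathcal I$ index the factors of the algebras $\mathbf E$ over $\overline{\mathbb F}_q$, at all points of $\overline S$. There is a Frobenius-equivariant map $\Sigma\to\mathcal I$, and $m_i=\sum_{\sigma\mapsto i}|\nu_\sigma|$.

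For a family $\mu=(\mu_i)_{i\in\mathcal I}$ of partitions of the $m_i$, let $o_\mu$ be the polar datum with flags of type $\mu$ and with the central $\bar t_v$ constructed in §4.1. It is defined over the field of definition of $\mu$. Expanding (5.1.1) in the $h_\mu$ over $\mathbb F_{q^k}$, we obtain
$$N_k(\mathfrak R)=\sum_{\mathrm{Frob}^k\mu=\mu}c_\mu(k)\,q^{-kd(o_\mu)/2}\,|\mathfrak M^e(o_\mu)(\mathbb F_{q^k})|.\tag{5.2.1}$$
The $c_\mu(k)$ are integers, periodic in $k$.

Let $\mu^0_i$ be the union of the dual partitions $\nu'_\sigma$ for $\sigma\mapsto i$. Then $d(o_{\mu^0})=d$. We have
$$e^\vee_\nu=h_{\nu'}+\cdots,\qquad(-1)^{m(l-1)}h_m[p_l]=h_m^l+\cdots,$$
where the omitted terms $h_\mu$ have a larger sum of squares of parts. The second formula follows from
$$\sum_mh_m[p_l]z^{ml}=\prod_{\zeta^l=1}\sum_mh_m(\zeta z)^m.$$
Hence $c_{\mu^0}(k)=1$, and all other terms of (5.2.1) have $d(o_\mu)<d$.

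### 5.3. Proof of Theorem 1.4

*Part (2).* By (5.2.1) and Theorem 4.2.1,
$$N_k(\mathfrak R)=q^{-kd/2}|\mathfrak M^e(o_{\mu^0})(\mathbb F_{q^k})|+O(q^{k(d-1)/2}).\tag{5.3.1}$$

Suppose $N_k(\mathfrak R)>0$ for some $k$. Replace $k$ by a multiple such that $\mathrm{Frob}^k$ acts trivially on $\Sigma$. Apply Proposition 3.3.1 to the genuine representations $\rho'_v=\bigotimes h_{\nu'_j}$. Since $\langle h_{\nu'},e_\nu\rangle=1$, we get
$$q^{-kd/2}|\mathfrak M^e(o_{\mu^0})(\mathbb F_{q^k})|\ge N_k(\mathfrak R).$$

So $\mathfrak M^e(o_{\mu^0})$ is non-empty, of pure dimension $d$. By the Lang–Weil estimate, (5.3.1) and Proposition A.1, it has only one geometric component. Formula (5.3.1) now gives (2). The same argument gives the irreducibility in Theorem 1.3.

*Part (1).* Fix $\mu$, and let $k_\mu$ be its period under Frobenius. We claim that $k\mapsto c_\mu(k)$ is a virtual character of a finite quotient of $k_\mu\mathbb Z$.

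Frobenius acts on the set $\bigsqcup_\sigma\{1,\dots,|\nu_\sigma|\}$ and normalizes the groups $\prod_\sigma\mathfrak S_{|\nu_\sigma|}\subseteq\prod_i\mathfrak S_{m_i}$. Consider the virtual character $\bigotimes e^\vee_{\nu_\sigma}$ of the first group, and the virtual character of the second given by the monomial functions dual to the $h_{\mu_i}$. Tensor induction extends both to the semidirect products with the group generated by $\mathrm{Frob}^{k_\mu}$.

Apart from the signs in (5.1.1), $c_\mu(k)$ is the trace of $\mathrm{Frob}^k$ on the virtual space of intertwiners between them. The product of the signs is the product of the signatures of $\mathrm{Frob}^k$ on $\bigsqcup_\sigma\{1,\dots,|\nu_\sigma|\}$ and on $\bigsqcup_i\{1,\dots,m_i\}$. This proves the claim.

Group the terms of (5.2.1) into Frobenius orbits and apply the Grothendieck–Lefschetz formula. We obtain $N_k(\mathfrak R)=\sum m_aa^k$, with integers $m_a$ and Weil numbers $a$. The $a$ are algebraic integers by Fatou's lemma, since all $N_k(\mathfrak R)$ are integers.

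Suppose finally that Frobenius acts trivially on $\Sigma$. Then $N_k(\mathfrak R)=P(q^k;\alpha_1^k,\dots,\alpha_{2g}^k)$, with one $P$ for all $k$. Let $\Xi$ be the multiplicative group generated by $q$ and the $\alpha_i$. Clearing the denominator of $P$, we see that $\sum m_a[a]$, multiplied by a non-zero polynomial in $[q]$, lies in the group ring $\mathbb Q[\Xi]$. Such a polynomial is not a zero divisor in $\mathbb Q[\overline{\mathbb Q}^\times]$. Decomposing along the cosets of $\Xi$ shows that every $a$ lies in $\Xi$. $\square$

## Appendix A. An upper bound for arbitrary local monodromy

For $d=0$, the following argument reduces to Katz's criterion for rigidity [Ka]. See [FKM] for bounds obtained from approximate orthogonality.

**Proposition A.1.** *For every $\mathfrak R$, generic or not, $N_k(\mathfrak R)\le q^{kd/2}(1+O(q^{-k/2}))$.*

*Proof.* We take $k=1$, with constants depending only on $g$, $n$, $d$ and $\deg S$. We may assume $N_1(\mathfrak R)>0$. Extend each local system $\mathcal L$ that is counted to $X-S$, with determinant of finite order. It is pure of weight $0$ by [L2]. The space $H^1(\overline X,j_*\mathcal End\,\mathcal L)$ is symplectic of dimension $d$, so $d=2m$ with $m\ge0$.

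Let $Z(\mathcal L,\mathcal L';z)=\sum_ia_i(\mathcal L,\mathcal L')z^i$ be the $L$-function of $j_*(\mathcal L\otimes\mathcal L'^\vee)$. It satisfies
$$Z(\mathcal L,\mathcal L';z)=\varepsilon(\mathcal L,\mathcal L')\,z^{d-2}\,Z(\mathcal L',\mathcal L;1/qz).$$
Consider the square matrix of size $N_1(\mathfrak R)$ with entries
$$M(\mathcal L,\mathcal L')=a_m(\mathcal L,\mathcal L')-q^{2-m}\varepsilon(\mathcal L,\mathcal L')\,a_{m-2}(\mathcal L',\mathcal L).$$
Each entry is the difference between the coefficients of $z^m$ in the expansions of $Z$ at $0$ and at $\infty$.

If $\mathcal L\ne\mathcal L'$, then $Z$ is a polynomial and the entry is $0$. If $\mathcal L=\mathcal L'$, then $Z=R(z)/((1-z)(1-qz))$ for a polynomial $R$. The symplectic form gives $R(1/q)=q^{-m}R(1)$. The entry is therefore
$$\frac{R(1)}{1-q}+\frac{q^mR(1/q)}{1-q^{-1}}=R(1),$$
which is non-zero by purity. So $M$ is invertible.

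We now bound its rank. Call a function *elementary* if it has the form $u(\mathcal L)u'(\mathcal L')$. At each place, the Frobenius-semisimplification of $\mathcal L$ is a sum of unramified twists of indecomposable representations that do not depend on $\mathcal L$. Hence the local constants of $\mathcal L\otimes\mathcal L'^\vee$ are elementary, and so are the inverse roots of its local $L$-factors. By Laumon's product formula [Lau], $\varepsilon$ is elementary.

The Euler product writes $a_i$ as a sum over effective divisors of degree $i$. For $i\le m$, each term is a sum of a bounded number of elementary functions. If the divisor is reduced and disjoint from $S$, the term is a product of traces, and so is itself elementary. There are $q^i(1+O(q^{-1/2}))$ such divisors and $O(q^{i-1})$ others. Therefore
$$N_1(\mathfrak R)=\operatorname{rank}M\le\operatorname{rank}(a_m)+\operatorname{rank}(a_{m-2})\le q^m(1+O(q^{-1/2})).\qquad\square$$
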